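\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}
\newtheorem*{conj}{Conjecture}
\newtheorem{mthm}{Theorem}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oP}{\bar{P}}
\newcommand{\oR}{\bar{R}}
\newcommand{\of}{\bar{f}}
\newcommand{\oG}{\bar{\Gamma}}
\newcommand{\tv}{\tilde{v}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Frac}{\mathrm{Frac}\,}
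\newcommand{\rd}{\mathrm{d}}

\numberwithin{equation}{section}

\title{K-stability of Fano complete intersections of index at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for the K-stability of a smooth Fano complete intersection in terms of its multidegree. As applications, we prove the K-stability conjecture for smooth complete intersections of Fano index at most three, in every dimension and codimension, and for all smooth Fano complete intersections of codimension at least two and dimension at most five.
\end{abstract}

\maketitle

\section{Introduction}

By the solution of the Yau--Tian--Donaldson conjecture \cite{CDS15,Tia15}, the K\"ahler--Einstein problem for a Fano manifold is a question about its K-stability. That question is still open for the most familiar Fano manifolds, the smooth complete intersections in projective space. In this article we give a sufficient condition that depends only on the degrees of the equations.

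Let $X\subseteq\bP^{n+c}$ be a smooth Fano complete intersection of dimension $n$ and multidegree $2\le d_1\le\dots\le d_c$, and let $r=n+c+1-\sum d_j$ be its Fano index. Let $b$ be the number of quadrics among the equations, and set
\begin{equation}\label{eq:numbers}
\begin{gathered}
e=\sum_{j=1}^c(d_j-1)=n+1-r,\qquad \sigma=\sum_{j=1}^c\Big(1-\frac1{d_j}\Big),\\
h=\max\Big\{0,\ \min\big\{b,\ \lceil n/2\rceil-1-(c-b)\big\}\Big\}.
\end{gathered}
\end{equation}

\begin{mthm}[Theorem \ref{thm:criterion}]\label{main-1}
Assume that $X$ is not a quadric hypersurface and that either
\begin{enumerate}
\item $b=0$ and $r\sigma\le e$, or
\item $r\le e$ and $r(\sigma-\frac h2)<e$.
\end{enumerate}
Then $X$ is uniformly K-stable.
\end{mthm}

The main application concerns the following conjecture, as formulated in \cite[Conjecture 1.2]{CDG26}.

\begin{conj}
Every smooth Fano complete intersection of $c\ge2$ hypersurfaces of degree at least two is K-stable.
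\end{conj}

Campo, DeVleming and Duarte Guerreiro \cite{CDG26} proved this for the general member of each family. For all smooth members, it is known for intersections of two quadrics \cite{AGP06} and in the following cases of index one: when $n\ge10c$ \cite{Zhu20}, when $n=3$ \cite{Zhu20,AZ23}, and when the multidegree is $(2,n)$ \cite{Hu26}. More is known for hypersurfaces. There, index one and index two are treated in \cite{Fuj19a} and \cite{AZ22}, and index three follows from \cite{AZ23} for $n\ge27$ and from \cite{LX26} in general. Theorem \ref{main-1} covers these three indices in arbitrary codimension.

\begin{mthm}[Theorem \ref{thm:index three}]\label{main-2}
Let $X$ be a smooth Fano complete intersection of index at most three that is neither a linear space nor a quadric. Then $X$ is uniformly K-stable. In particular, it admits a K\"ahler--Einstein metric.
\end{mthm}

We do not settle the conjecture in higher index, but the criterion gives two further cases.

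\begin{mthm}[Corollary \ref{cor:further}]\label{main-3}
The conjecture holds if $n\le5$. It also holds if $r=4$, $n\ge7$ and no $d_j$ equals three.
\end{mthm}

The proof starts from a valuation $v$ computing the stability threshold of $X$, together with the degeneration of $X$ that it induces \cite{BLZ22,LXZ22}. We extend $v$ to $\bP^{n+c}$ so that all the equations of $X$ have the same value $u$, and we take $u$ as small as possible. The partial derivatives then induce commuting vector fields on the degenerate ambient space, and these span a distribution of rank at least $c$. If the rank is $c$, we use their flows to construct valuations that contradict the optimality of the degeneration. If the rank is larger, then $u$ is at most the log discrepancy of $v$, and we bound the expected vanishing order of $v$ directly by counting jets along the quadric equations.

\subsection{Structure of the paper}
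Section \ref{sec:pre} contains the facts about valuations on cones that we need. In Section \ref{sec:lift} we extend a destabilizing valuation to the ambient space. The two cases described above are analyzed in Section \ref{sec:cases}. Theorems \ref{main-1}, \ref{main-2} and \ref{main-3} are proved in Section \ref{sec:proof}.

\section{Preliminary}\label{sec:pre}

\subsection{Notation and conventions}
The ground field is $\bC$, and we use the terminology of \cite{KM98} for singularities of pairs. A \emph{cone} is a finitely generated normal Gorenstein graded domain $C=\bigoplus_{m\ge0}C_m$ with $C_0=\bC$ and $C_1\ne0$. Its canonical module has a homogeneous generator $\omega$, unique up to a scalar.

By a \emph{valuation on $C$} we mean a valuation $w$ of $\Frac C$ that is invariant under the $\bG_m$-action and has the form $a\cdot\ord_E$, where $a\in\bQ_{\ge0}$ and $E$ is a prime divisor on a normal variety birational to $\Spec C$. We do not require $w$ to have a center on $\Spec C$, so it may take negative values on $C$. Its log discrepancy is $A(w)=a(1+\ord_E\omega)$. Let $W_m(w)$ be the sum of the values of $w$ on a basis of $C_m$ compatible with $w$. We set
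\[
S(w)=\lim_{m\to\infty}\frac{W_m(w)}{m\dim C_m},\qquad \hS(w)=\dim C\cdot S(w).
\]
The infimum and the supremum of $w(s)/\deg s$, over nonzero homogeneous $s$ of positive degree, are denoted by $\mu(w)$ and $T(w)$. If $w\ge0$ on $C$, then
\begin{equation}\label{eq:BJ}
T(w)\le\hS(w)\quad\text{and}\quad W_m(w)\le(1+o(1))\,m\dim C_m\cdot S(w),
\end{equation}
where the error term does not depend on $w$. For these facts and the existence of the limit, see \cite[Section 2]{BJ20}. There $m$ is sufficiently divisible, and the general case follows on multiplying by powers of an element of $C_1$.

Suppose that $C$ has a second grading, by rational numbers that we call \emph{weights}, and that $w$ is invariant under both torus actions. We then call $w$ \emph{bihomogeneous}. For $\lambda\in\bQ$ we may \emph{twist} $w$ by adding $\lambda$ times the weight to its value on each bihomogeneous element. This gives another valuation, and it adds $\lambda$ times the weight of $\omega$ to $A(w)$. In particular, every valuation can be twisted by the degree.

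When $\gr_wC$ is formed, we refer to the grading by the values of $w$ as the weight.

\begin{lem}\label{lem:weight}
Suppose that $\gr_wC$ is finitely generated and normal. Then its canonical module is generated by an element of degree $\deg\omega$ and weight $A(w)$.
\end{lem}

\begin{proof}
We may assume that $w$ is integer valued. On the spectrum of the Rees algebra $\bigoplus_\lambda\{w\ge\lambda\}\tau^{-\lambda}$, the form $\tau^{-A(w)}\omega\wedge\rd\tau/\tau$ has a simple pole along $(\tau=0)$ and no other zeros or poles; compare \cite[Proposition 4.11]{BHJ17}. Its residue is the required generator.
\end{proof}

\subsection{K-stability and optimal degenerations}
For a klt pair $(X,\Delta)$ and an ample $\bQ$-line bundle $L$, the stability threshold is
\[
\delta(X,\Delta;L)=\inf_E\frac{A_{X,\Delta}(E)}{S(L;E)},\qquad S(L;E)=\frac1{(L^n)}\int_0^\infty\mathrm{vol}(L-sE)\,\rd s,
\]
where $E$ runs over the prime divisors over $X$. A Fano manifold with $-K_X\sim rL$ is uniformly K-stable if and only if $\delta(X;L)>r$ \cite{FO18,BJ20}.

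Let $X$ be a smooth Fano complete intersection of dimension $n$ and index $r$, with hyperplane class $L$ and homogeneous coordinate ring $R$. The nontrivial valuations $w$ on $R$ with $\mu(w)=0$ correspond to the rational multiples of divisorial valuations on $X$, and this correspondence preserves $A$ and $S$. We will use the optimal destabilization theorem in the following form.

\begin{thm}[\cite{BLZ22,LXZ22}]\label{thm:optimal}
Let $\Gamma=\frac1l(g=0)$ with $0\ne g\in R_l$, and let $0\le\varepsilon<r$ be a rational number such that $(X,\varepsilon\Gamma)$ is klt. Assume that $\delta:=\delta(X,\varepsilon\Gamma;L)\le r-\varepsilon$. Then $\delta\in\bQ_{>0}$, and there is a nontrivial integer valued valuation $v$ on $R$ with $\mu(v)=0$ such that:
\begin{enumerate}
\item $A(v)=\varepsilon v(\Gamma)+\delta S(v)$;
\item $\oR=\gr_vR$ is a cone;
\item if $\oG=\frac1l(\bar g=0)$, where $\bar g\in\oR$ is the initial form of $g$, then every valuation $w$ on $\oR$ satisfies
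\[
A(w)\ge\varepsilon w(\oG)+\delta S(w)+(r-\varepsilon-\delta)\mu(w).
\]
\end{enumerate}
\end{thm}

\begin{proof}
By \cite[Theorem 1.2]{LXZ22} and \cite{BLZ22}, $\delta$ is rational and is computed by a divisorial valuation $v$. Moreover $v$ induces a special test configuration $\cX$, whose central fiber satisfies $\delta(X_0,\varepsilon\Gamma_0;L_0)=\delta$. The Rees algebra of $v$ is the section ring of the extension of $L$ to $\cX$. Hence its spectrum is plt along the central fiber (see \cite[Section 3.1]{Kol13}), and $\oR$ is normal and Cohen--Macaulay. It is Gorenstein by Lemma \ref{lem:weight}.

Since $\cX$ is smooth along the smooth locus of $X_0$, the punctured spectrum of $\oR$ is a $\bG_m$-bundle over $X_0$ in codimension one. So for $\mu(w)=0$, statement (3) says that $\delta(X_0,\varepsilon\Gamma_0;L_0)\ge\delta$. The general case follows by twisting by the degree.
\end{proof}

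\subsection{Adjunction on cones}
The next lemma is proved by the method of compatible bases from \cite{AZ22}.

\begin{lem}\label{lem:adjunction}
Let $C$ be a cone and let $0\ne f\in C_d$ be such that $C'=C/(f)$ is a cone. Let $B$ be a nonnegative rational combination of divisors of homogeneous elements not divisible by $f$, and let $\theta>0$ and $t\ge0$ be rational. Assume that
\[
A(w')\ge w'(B|_{C'})+\theta\hS(w')+t\mu(w')
\]
for all valuations $w'$ on $C'$. Then all valuations $w$ on $C$ satisfy
\[
A(w)\ge w(B)+\Big(1-\frac\theta d\Big)w(f)+\theta\hS(w)+t\mu(w).
\]
\end{lem}

\begin{proof}
Let $\nu=\dim C$. The assumption, applied to the twists of the trivial valuation, gives $\deg\omega-d=\deg B+\theta(\nu-1)+t$. So the conclusion is unaffected by twisting by the degree, and we may assume that $w$ is centered at the vertex. Let $\mathfrak a$ be the ideal generated by $C_M$, with $M$ sufficiently divisible. Then $w(\mathfrak a)=M\mu(w)$, and the same holds for every nonnegative valuation on $C'$.

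Choose a basis of $C_m$ compatible with both $w$ and the $f$-adic filtration \cite[Lemma 3.1]{AZ22}. The sum of the divisors of its members, divided by $m\dim C_m$, has the form $a_m(f=0)+G_m$. Here $a_m\to\frac1{d\nu}$, and $m\dim C_m\cdot G_m|_{C'}$ is the sum of the divisors of bases of the spaces $C'_{m-id}$, $i\ge0$. By \eqref{eq:BJ},
\[
\nu\cdot w'(G_m|_{C'})\le(1+o(1))\hS(w')
\]
uniformly for $w'\ge0$. Fix a rational number $0<\eta<1$. It follows that for $m\gg0$ the boundary $\eta(B+\theta\nu G_m)$, together with $\mathfrak a^{\eta t/M}$, restricts to a klt boundary on $\Spec C'$. Indeed, this can be checked on an equivariant log resolution, and $\hS(w')>0$ for nontrivial $w'\ge0$. We represent $\mathfrak a$ by general members of $C_M$ and apply inversion of adjunction \cite[Theorem 5.50]{KM98} to get
\[
A(w)\ge w(f)+\eta\big(w(B)+\theta\nu\,w(G_m)+t\mu(w)\big).
\]
As $\nu\,w(G_m)\to\hS(w)-\frac1dw(f)$, it remains to let $m\to\infty$ and $\eta\to1$.
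\end{proof}

\subsection{Derivations of negative degree}
Let $D\ne0$ be a derivation of a cone $C$, homogeneous of degree $-k<0$. It is locally nilpotent. For a valuation $w$ on $C$ we set
\[
w(D)=\inf_{0\ne s\in C}\big(w(Ds)-w(s)\big).
\]

\begin{lem}\label{lem:flow}
Let $a\in\bQ_{>0}$. The formula
\[
w^a(s)=\min_{i\ge0}\big\{w(D^is)-i(w(D)+a)\big\}\qquad(s\in C)
\]
defines a valuation on $C$, and:
\begin{enumerate}
\item $A(w^a)=A(w)-a$;
\item $w^a(s)\ge w(s)-\frac ak\deg s$ for homogeneous $s$;
\item $\hS(w^a)\ge\hS(w)-\frac ak$. This inequality is strict if there is some $\beta<\frac1k$ such that $D^iC_m=0$ whenever $i>\beta m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be the kernel of $D$ in $\Frac C$. There is $z\in\Frac C$ with $Dz=1$ and $C\subseteq F[z]$. The flow of $D$ preserves $\omega$, so $\omega=\omega_F\wedge\rd z$ for a top form $\omega_F$ of $F$. Since $w$ is an Abhyankar valuation, after a finite extension of $F$ it extends to a Gauss valuation
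\[
\textstyle\sum_i c_i(z-\zeta)^i\mapsto\min_i\{w(c_i)+i\gamma\},
\]
see \cite[1.4.4]{Ber90}. Thus $w(D)\ge-\gamma$, and the minimal polynomial of $\zeta$ shows that equality holds. Then $w^a$ is the restriction of the Gauss valuation with $\gamma$ replaced by $\gamma-a$. The log discrepancy of the Gauss valuation is $\gamma$ plus that of $w|_F$ with respect to $\omega_F$, and log discrepancies with respect to a fixed form do not change in finite extensions. This proves (1). Statement (2) holds because $D^is=0$ for $ik>\deg s$.

For (3), embed $C_m$ in $\bigoplus_{i\ge0}C_{m-ik}$ by $s\mapsto(D^is)_i$. Choose a basis of each summand compatible with $w$, and give a basis element $s'$ of the $i$-th summand the value $w(s')-i(w(D)+a)$. Then $W_m(w^a)$ is the smallest total value of a nonzero Pl\"ucker coordinate of $C_m$. For $a=0$ this minimum is $W_m(w)$. The projection of $C_m$ to the summands with $i\ge l$ factors through $D^l$, so a nonzero Pl\"ucker coordinate involves at most $\dim D^lC_m$ basis elements from those summands. Hence
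\[
W_m(w^a)\ge W_m(w)-a\sum_{l\ge1}\dim D^lC_m .
\]
We have $\sum_{l\ge1}\dim C_{m-lk}\sim\frac{m\dim C_m}{k\dim C}$, and the terms with $l>\beta m$ make up a positive proportion of this sum if $\beta<\frac1k$. This gives both assertions.
\end{proof}

\section{Lifting to projective space}\label{sec:lift}

We fix the following notation for this section and the next. Let $N=n+c$ and $P=\bC[x_0,\dots,x_N]$. Let $X\subseteq\bP^N$ be a smooth Fano complete intersection, other than a quadric hypersurface, with equations $f_1,\dots,f_c$ of degrees $2\le d_1\le\dots\le d_c$. Put $R=P/(f_1,\dots,f_c)$, and let $e,\sigma,h$ be as in \eqref{eq:numbers}. We assume that $\Gamma$ and $\varepsilon$ satisfy the hypotheses of Theorem \ref{thm:optimal} and that $2\varepsilon<\frac e{n+1}$. Let $\delta$, $v$ and $\oR$ be given by that theorem, and set
\[
\theta=\frac\delta{n+1},\qquad t=r-\varepsilon-\delta\ge0 .
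\]
Note that $\theta+2\varepsilon<1$. The main case is $\varepsilon=0$. The boundary is only needed to pass from K-semistability to K-stability.

\begin{defn}
Let $u\in\bQ_{>0}$. A \emph{lift of level $u$} is a nonnegative valuation $\tv$ on $P$ with the following properties: $\tv(f_j)=u$ for all $j$; the quotient filtration on $R$ is the filtration of $v$; and the kernel of the induced surjection $\oP:=\gr_{\tv}P\to\oR$ is generated by the initial forms $\of_1,\dots,\of_c$.
\end{defn}

For a lift, the Hilbert series of $\oP$ and $\oR$ are those of $P$ and $R$. Hence the $\of_j$ form a regular sequence \cite[Corollary 3.2]{Sta78}. As $\oR$ is a cone, so are $\oP$ and all the rings $\oP/(\of_1,\dots,\of_j)$.

We construct lifts by a Gr\"obner argument. Fix bihomogeneous generators $\bar y_i$ of $\oR$ and finitely many bihomogeneous generators $\rho_k(Y)$ of their ideal of relations. A \emph{presentation} consists of homogeneous elements $y_i\in P$ whose images in $R$ have initial forms $\bar y_i$, together with polynomials $\tilde\rho_k(Y,F)$, homogeneous of degree $\deg\rho_k$ for $\deg F_j=d_j$, such that
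\[
\tilde\rho_k(y,f)=0,\qquad\tilde\rho_k(Y,0)=\rho_k(Y)+(\text{terms of higher weight}).
\]
Presentations exist, because the $y_i$ generate the filtration of $v$ on $R$, and the $y_i$ and $f_j$ together generate $P$. The \emph{threshold} of a presentation is the least $u\ge0$ such that, when the $F_j$ are given weight $u$, no monomial of any $\tilde\rho_k$ has weight smaller than that of $\rho_k$. There are finitely many monomials in each degree, so only finitely many numbers occur as thresholds, and they are rational.

\begin{lem}\label{lem:presentation}
\begin{enumerate}
\item If $u\in\bQ_{>0}$ is at least the threshold of some presentation, then there is a lift of level $u$.
\item If there is a lift of level $u$, then some presentation has threshold at most $u$. If moreover $\oP\to\oR$ has a section that is a homomorphism of bigraded rings, then some presentation has threshold less than $u$.
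\end{enumerate}
\end{lem}

\begin{proof}
(1) Filter $P$ by the image of the weight filtration of $\bC[Y,F]$, and let $\oP$ be the associated graded ring. It is generated by the classes of the $y_i$ and the classes $\of_j$ of the $f_j$ in weight $u$, and it surjects onto $\oR$. The lowest weight part of $\tilde\rho_k$ is a relation in $\oP$ that reduces to $\rho_k$ modulo the $\of_j$. Hence $\oP/(\of_1,\dots,\of_c)=\oR$. As above, the $\of_j$ form a regular sequence and $\oP$ is a domain of dimension $N+1$. So the filtration comes from a valuation, and this valuation is a lift.

(2) Lift the $\bar y_i$ to bihomogeneous elements of $\oP$, and these to homogeneous elements $y_i\in P$. The $y_i$ and $f_j$ generate the filtration of $\tv$. The value of $\rho_k$ on the lifts in $\oP$ lies in $(\of_1,\dots,\of_c)$. We may therefore choose $\tilde\rho_k$ with no monomial of weight smaller than that of $\rho_k$. If the lifts are given by a section, then this value is zero, and we may choose all the monomials of $\tilde\rho_k-\rho_k$ of strictly larger weight.
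\end{proof}

Let $\tv$ be a lift of level $u$. Lemma \ref{lem:weight} and adjunction give the first of the following formulas. The second holds because $\oP\cong\oR\otimes\bC[\of_1,\dots,\of_c]$ as bigraded vector spaces.
\begin{equation}\label{eq:A and S}
A(\tv)=A(v)+cu,\qquad\hS(\tv)=\hS(v)+\sum_j\frac u{d_j}.
\end{equation}
We lift $\bar g$ to a bihomogeneous element of $\oP$ and keep the notation $\oG$ for the resulting $\bQ$-divisor. Let $\oP^0=P/\{\tv>0\}$ be the weight zero part of $\oP$. It is the homogeneous coordinate ring of the center $Z\subseteq X$ of $v$. For a valuation $w$ on $\oP$, let $\kappa(w)$ be the minimum of $w$ on the linear forms of $\oP^0$.

\begin{prop}\label{prop:inequality}
Every bihomogeneous valuation $w$ on $\oP$ with $w(\of_j)\ge0$ for all $j$ satisfies
\[
A(w)\ge\varepsilon w(\oG)+\theta\hS(w)+t\kappa(w).
\]
\end{prop}

\begin{proof}
Starting from Theorem \ref{thm:optimal}(3) and applying Lemma \ref{lem:adjunction} $c$ times, we get
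\[
A(w)-\sum_j\Big(1-\frac\theta{d_j}\Big)w(\of_j)-\varepsilon w(\oG)-\theta\hS(w)\ge t\mu(w)
\]
for all $w$. Twist $w$ by $\lambda$ times the weight. By \eqref{eq:A and S}, the left side changes by $\lambda(A(v)-\varepsilon v(\Gamma)-\theta\hS(v))$, which is zero. For $\lambda\gg0$ the right side becomes $t\kappa(w)$, since $\oP$ is finitely generated and $\oP^0$ is generated in degree one.
\end{proof}

The next lemma is an algebraic counterpart of the Lichnerowicz obstruction of \cite{GMSY07}. We write $\partial_i=\partial/\partial x_i$.

\begin{lem}\label{lem:partials}
We have $\tv(\partial_is)\ge\tv(s)-u$ for all $s\in P$ and all $i$. In particular, $u\ge T(v)$.
\end{lem}

\begin{proof}
By the Leibniz rule, the maximum $u'$ of $\tv(s)-\tv(\partial_is)$ is attained on a lift of a generator of $\oP$. So $\partial_i$ induces a nonzero derivation $D$ of $\oP$ of degree $-1$ and weight $-u'$. If $u'>u$, then $D$ kills $\oP^0$ and all the $\of_j$. Apply Lemma \ref{lem:flow} to the trivial valuation, with $a=1$. Proposition \ref{prop:inequality} then gives $-1\ge-\varepsilon-\theta$, a contradiction. Finally, every nonzero $s\in P_m$ has a derivative of order $m$ that is a nonzero constant, so $\tv(s)\le mu$.
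\end{proof}

\begin{cor}\label{cor:minimal}
There is a lift of smallest level. For such a lift, $\oP\to\oR$ has no section that is a homomorphism of bigraded rings.
\end{cor}

\begin{proof}
By Lemmas \ref{lem:presentation}(1) and \ref{lem:partials}, every threshold is at least $T(v)>0$. Take the smallest threshold and apply Lemma \ref{lem:presentation}.
\end{proof}

From now on $\tv$ is a lift of smallest level $u$. By Lemma \ref{lem:partials}, the $\partial_i$ induce commuting derivations $D_0,\dots,D_N$ of $\oP$, possibly zero, of degree $-1$ and weight $-u$. They kill $\oP^0$, and
\[
\varphi_{ij}:=D_i\of_j\in\oP^0
\]
is the restriction of $\partial_if_j$ to $Z$. Since $X$ is smooth,
\begin{equation}\label{eq:rank}
\text{the matrix $(\varphi_{ij})$ has rank $c$ at every point of $Z$.}
\end{equation}

We end the section with a first bound on $\hS(v)$. Its equality case is a Hilbert--Mumford computation of the kind made in \cite{Ben14}.

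\begin{lem}\label{lem:ambient}
We have $\hS(v)-A(v)\le\sigma u$. The inequality is strict if $\varepsilon=0$.
\end{lem}

\begin{proof}
By \eqref{eq:A and S}, the inequality says that $\hS(\tv)\le A(\tv)$, which holds because $\bP^N$ is K-semistable. Suppose that $\varepsilon=0$ and that equality holds. Then the test configuration of $\bP^N$ induced by $\tv$ has vanishing Donaldson--Futaki invariant \cite{Fuj19b}. It is a product, since $\bP^N$ is K-polystable. Hence $\tv$ is monomial in suitable linear coordinates and $\oP$ is a polynomial ring.

By Lemma \ref{lem:partials}, the weights of the variables lie in $[0,u]$. Let $x_0,\dots,x_k$ be the variables of weight $0$, let $z_1,\dots,z_l$ be those of weight $u$, and write $y$ for the others. Then
\[
\of_j=\sum_{i=1}^l\psi_{ij}(x)z_i+g_j(x,y).
\]
By \eqref{eq:rank}, the matrix $(\psi_{ij})$ has rank $c$ everywhere on $\bP^k$. Its entries are forms of positive degree, so $l\ge k+c$. Let $w$ be the monomial valuation with values $1$, $0$ and $1-d_1$ on the variables $x$, $y$ and $z$ respectively. Then $w(\of_j)\ge0$, $\kappa(w)=1$, and
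\[
A(w)=\hS(w)=k+1-l(d_1-1)<0,
\]
because $c\ge2$ or $d_1\ge3$. As $\theta<1$, this contradicts Proposition \ref{prop:inequality}.
\end{proof}

\section{The limits of the partial derivatives}\label{sec:cases}

Let $q$ be the dimension of the span of $D_0,\dots,D_N$ over $\Frac\oP$. By \eqref{eq:rank} we have $q\ge c$. In this section we treat the cases $q=c$ and $q>c$ separately.

\subsection{The case of minimal rank}

\begin{prop}\label{prop:minimal rank}
Assume that $q=c$. Then $t\le\varepsilon$. If $\varepsilon=0$, then also $d_1=2$ and $T(v)>2S(v)$.
\end{prop}

The idea is that the vector fields $\partial/\partial\of_j$ are well defined on a dense open set, and one of them has a pole because $u$ is minimal. We apply Lemma \ref{lem:flow} to the divisor along which the pole occurs.

\begin{proof}
The span of the $D_i$ has a unique basis $\eta_1,\dots,\eta_c$ with $\eta_j\of_l=\delta_{jl}$. Each $\eta_j$ has degree $-d_j$ and weight $-u$, and it kills $\oP^0$. The span is closed under brackets, so the $\eta_j$ commute. If they all preserved $\oP$, then $\oP$ would be a polynomial ring in the $\of_j$ over their common kernel, contrary to Corollary \ref{cor:minimal}. So the set $J$ of those $j$ for which $\eta_j$ does not preserve $\oP$ is nonempty. Choose $j\in J$ with $d:=d_j$ minimal. Then
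\[
D_i':=\sum_{l\in J}\varphi_{il}\eta_l=D_i-\sum_{l\notin J}\varphi_{il}\eta_l
\]
is a derivation of $\oP$ of degree $-1$ and weight $-u$.

Since $\oP$ is normal, $\eta_j$ has a pole along some prime divisor of $\Spec\oP$. Let $\Pi$ be any such divisor and let $p\ge1$ be the order of the pole. The valuation $w=\ord_\Pi$ is bihomogeneous and $A(w)=1$. Put $\kappa=\kappa(w)$ and choose a linear form $x\in\oP^0$ with $w(x)=\kappa$. By \eqref{eq:rank}, for $M\gg0$ there are $h_i\in\oP^0$ of degree $M+1-d$ with $\sum_ih_i\varphi_{il}=x^M\delta_{jl}$ for all $l$. Thus
\[
x^M\eta_j=\sum_ih_iD_i' .
\]
As $w(h_i)\ge\kappa(M+1-d)$, there is an $i$ such that the vector field $D_i'$ vanishes along $\Pi$ to order at most $\kappa(d-1)-p$. This order is nonnegative, so $\kappa\ge1$. In other words, all linear forms of $\oP^0$ vanish on $\Pi$. Comparing $w$ with the $x$-adic filtration gives $\hS(w)\ge1$.

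A vector field that kills $x$ and is regular at the generic point of $\Pi$ is tangent to $\Pi$. So if a derivation $D$ kills $x$, then $w(D)$ is its order of vanishing along $\Pi$. In particular,
\[
w(D_i')\le\kappa(d-1)-p .
\]
Suppose that $p\ge2$, and apply Lemma \ref{lem:flow} to $w$ and $D_i'$ with $a=2$. For every $l$ we have $w(D_i'\of_l)\ge\kappa(d-1)$, by the choice of $j$, and $(D_i')^2\of_l=0$. Hence $w^a(\of_l)\ge0$. Also $\kappa(w^a)=\kappa$. Proposition \ref{prop:inequality} gives $-1\ge-2\varepsilon-\theta$, a contradiction.

Therefore all poles of $\eta_j$ are simple, and $x$ vanishes along each of them. So $D=x\eta_j$ is a derivation of $\oP$, of degree $1-d$ and weight $-u$, with $w(D)=\kappa-1$ and $D\of_l=\delta_{jl}x$. Apply Lemma \ref{lem:flow} to $w$ and $D$ with $a=1$. We find $w^a(\of_l)\ge0$, $\kappa(w^a)=\kappa\ge1$ and
\[
A(w^a)=0,\qquad w^a(\oG)\ge-1,\qquad\hS(w^a)\ge\hS(w)-\frac1{d-1}\ge0 .
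\]
Proposition \ref{prop:inequality} now gives $\theta\hS(w^a)+t\le\varepsilon$. This proves that $t\le\varepsilon$.

Assume that $\varepsilon=0$. Then $t=0$ and $\hS(w^a)=0$. So $d=2$, and equality holds in Lemma \ref{lem:flow}(3). The weights in $\oP_m$ lie between $0$ and $m\cdot\max\{T(v),u/2\}$, and $D$ lowers weights by $u$. The equality therefore forces $T(v)\ge u$. Finally, $t=0$ means that $A(v)=rS(v)$. Since $\sigma\le e/2$, Lemma \ref{lem:ambient} gives
\[
eS(v)=\hS(v)-A(v)<\frac{eu}2 .
\]
Hence $T(v)\ge u>2S(v)$.
\end{proof}

\subsection{The case of larger rank}

\begin{prop}\label{prop:larger rank}
Assume that $q>c$. Then $u\le A(v)$ and
\[
\hS(v)-A(v)\le\Big(\sigma-\frac h2\Big)u+\big(A(v)-u\big).
\]
\end{prop}

To improve on Lemma \ref{lem:ambient}, we cut $h$ of the quadrics with a linear space so as to obtain a scheme of dimension $h$ and degree $2^h$ that contains no line through a chosen point. Its Seshadri constant at that point is $2$, the largest value that its degree allows. The technique of bounding stability thresholds by Seshadri constants of linear sections is due to \cite{AZ23}. We have to keep track of the value of the equations and of one extra direction, so we carry out the jet count directly, in the form of a generalized Wronskian.

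The linear section is supplied by the following lemma, a variant of the argument for the finiteness of the Gauss map \cite{Zak93}.

\begin{lem}\label{lem:height}
Let $\bk\supseteq\bC$ be an algebraically closed field and let $\Lambda\subseteq\bP^N_\bk$ be a linear subspace of dimension $n-1$. Then the common zero locus of the quadrics $f_1,\dots,f_b$ has codimension at least $h$ in $\Lambda$.
\end{lem}

\begin{proof}
Suppose that it has an irreducible component $V$ of codimension $h'<h$. Then $h'<b$ and $2h'\le n-3-2(c-b)$. The differentials of $f_1|_\Lambda,\dots,f_b|_\Lambda$ span a space of dimension at most $h'$ at a general point of $V$, and hence at every point of $V$. The intersection $V\cap X$ has dimension at least $n-1-h'-(c-b)\ge0$. So the closed set
\[
\Big\{(p,[\lambda])\in(V\cap X)\times\bP^{b-1}\ \Big|\ \sum\lambda_j\,\rd(f_j|_\Lambda)(p)=0\Big\}
\]
has dimension at least
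\[
\big(n-1-h'-(c-b)\big)+(b-h'-1)\ge c+1 .
\]
Since $\Lambda$ has codimension $c+1$, the vanishing of $\sum\lambda_j\,\rd f_j(p)$ is given on this set by $c+1$ equations of bidegree $(1,1)$. They have a common zero, which contradicts the smoothness of $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:larger rank}]
We may assume that $\tv(x_0)=0$. We identify $P_m$ with the polynomials of degree at most $m$ in the affine coordinates $X_i=x_i/x_0$, and regard $\tv$ as a valuation of $\bC(\bP^N)$. It is a multiple of $\ord_E$ for some divisor $E$. Extend it to an algebraic closure $K$ of $\bC(\bP^N)$, with valuation ring $\cO$ and residue field $\bk$, and choose $\pi\in K$ with $\tv(\pi)=u$. Let $p=(p_1,\dots,p_N)\in\cO^N$ be the tautological point, whose coordinates are the $x_i/x_0$ viewed as elements of $K$. Its reduction $\bar p$ lies in $X(\bk)$.

\smallskip
\emph{Step 1: Taylor expansion.}
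Let $\xi_1,\dots,\xi_N$ be local coordinates at a general point of $E$, with $E=(\xi_1=0)$. The derivations $\vartheta_1=\xi_1\partial/\partial\xi_1$ and $\vartheta_i=\partial/\partial\xi_i$ ($i\ge2$) commute and do not decrease $\tv$. The Taylor expansion $s\mapsto\sum_\alpha\vartheta^\alpha(s)y^\alpha/\alpha!$ of polynomials with complex coefficients extends $\cO$-linearly to a ring homomorphism
\[
\Theta\colon\cO[X_1,\dots,X_N]\to\cO[[y_1,\dots,y_N]],
\]
whose constant term is evaluation at $p$. By construction,
\begin{equation}\label{eq:Taylor}
\text{for $s\in P_m$, every coefficient of $\Theta(s)$ has value at least $\tv(s)$.}
\end{equation}
This remains true after any change of the coordinates $y$ that is defined over $\cO$ and fixes the origin.

Let $\cL\subseteq\cO^N$ be the lattice spanned by the vectors $\vartheta_i(p)$, that is, the image of the linear part of $\Theta$. For a direct summand $M\subseteq\cO^N$, let $\iota(M)\ge0$ be the value of the determinant of the inclusion $\cL\cap M\subseteq M$. Then $\iota(\cO^N)=A(\tv)$, and $\iota(M')\le\iota(M)$ if $M'\subseteq M$. For a derivation $\vartheta$ of $\bC(\bP^N)$ and $\lambda\in K$, we have $\lambda\vartheta(p)\in\cL$ if and only if $\vartheta$ decreases $\tv$ by at most $\tv(\lambda)$. In particular $\pi\cO^N\subseteq\cL$, by Lemma \ref{lem:partials}.

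\smallskip
\emph{Step 2: a tangent direction of weight $u$.}
The Jacobian $\rd f(p)\colon\cO^N\to\cO^c$ is surjective, as $X$ is smooth. By \eqref{eq:Taylor} it maps $\cL$ into $\pi\cO^c$. Let $M_0$ be its kernel and let $M_0'$ be a complement. Since $\pi\cO^N\subseteq\cL$, we have
\begin{equation}\label{eq:splitting}
\cL=(\cL\cap M_0)\oplus\pi M_0' .
\end{equation}
Hence $\iota(M_0)=A(\tv)-cu=A(v)$.

The Euler field does not decrease $\tv$, so $D_0$ lies in the span of $D_1,\dots,D_N$. As $q>c$, we may renumber so that $D_1,\dots,D_{c+1}$ are independent and $\det(\varphi_{ij})_{1\le i,j\le c}\ne0$. Let $\Delta_i$ be the signed maximal minors of the matrix $(\partial_if_j)_{1\le i\le c+1,\,j}$. The derivation $\sum\Delta_i\partial_i$ kills $x_0$ and all the $f_j$, and it induces a nonzero derivation of $\oP$ of weight $-u$. After dehomogenizing, it gives a vector in $M_0$ whose multiple by $\lambda\in K$ lies in $\cL$ only if $\tv(\lambda)\ge u$. So the largest elementary divisor of $\cL\cap M_0\subseteq M_0$ has value $u$. By the Smith normal form, there is a summand $M\subseteq M_0$ of rank $n-1$ with
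\[
\iota(M)=A(v)-u .
\]
This proves that $u\le A(v)$. If $h=0$, the proposition now follows from Lemma \ref{lem:ambient}. We assume from now on that $h\ge1$.

\smallskip
\emph{Step 3: adapted coordinates.}
Apply Lemma \ref{lem:height} to the closure of $\bar p+M\otimes\bk$. On this affine space each quadric equation is equal to its quadratic part at $\bar p$. So after replacing $f_1,\dots,f_b$ by general linear combinations, we find a summand $H\subseteq M$ of rank $h$ such that the restrictions $Q_1,\dots,Q_h$ to $H$ of the quadratic parts of $f_1,\dots,f_h$ form a regular sequence over $\bk$.

For $j\le h$, let $G_j=f_j-f_j(p)$ and let $z_j$ be its linear part at $p$. Let $M_1\supseteq M_0$ be the common kernel of the $z_j$. Complete the $z_j$ to affine coordinates over $\cO$ centered at $p$,
\[
a_1,\dots,a_h,\qquad\ell_1,\dots,\ell_{N-2h},\qquad z_1,\dots,z_h,
\]
so that $H=(\ell=z=0)$. Put $\iota_1=\iota(H)$ and $\iota_2=\iota(M_1)-\iota(H)$. The splitting \eqref{eq:splitting} also holds for $M_1$, so
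\begin{equation}\label{eq:iotas}
A(\tv)=hu+\iota_1+\iota_2,\qquad\iota_1\le A(v)-u .
\end{equation}

Next we choose coordinates $\alpha_1,\dots,\alpha_h$, $\beta_1,\dots,\beta_{N-2h}$, $\gamma_1,\dots,\gamma_h$ on $\cO[[y]]$. We require that the linear part of $\Theta$ maps the $\alpha$-space onto $\cL\cap H$ and the $(\alpha,\beta)$-space onto $\cL\cap M_1$, and that $\gamma_j=\pi^{-1}\Theta(G_j)$. This is possible by \eqref{eq:Taylor} and the splitting. Give $\alpha$, $\beta$ and $\gamma$ the orders $1$, $\frac32$ and $3$. The terms of lowest order of $\Theta(a)$, $\Theta(\ell)$, $\Theta(G_j)$ and $\Theta(z_j)$ are then
\begin{equation}\label{eq:leading}
U_1\alpha,\qquad U_2\beta,\qquad\pi\gamma_j,\qquad-Q_j(U_1\alpha),
\end{equation}
where $U_1$ and $U_2$ are square matrices over $\cO$ whose determinants have values $\iota_1$ and $\iota_2$. For the last entry, note that $\Theta(z_j)$ has order at least two and that $G_j-z_j$ is a quadratic form in $(a,\ell,z)$ restricting to $Q_j$ on $H$.

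\smallskip
\emph{Step 4: the Wronskian.}
Let $a^B$ run over a monomial basis of $\bk[a]/(Q_1,\dots,Q_h)$, so that $|B|\le h$. The products $Q^Ia^B$ form an $\cO$-basis of $\cO[a]$. Moreover, $x_0$ and the homogenizations of $G$, $\ell$ and $z$ form a system of parameters of $\bk[x_0,\dots,x_N]$ with the same quotient ring. Therefore the products
\begin{equation}\label{eq:basis}
G^F\ell^Jz^Ia^B,\qquad2|F|+|J|+|I|+|B|\le m,
\end{equation}
form an $\cO$-basis of $P_m\otimes\cO$. Consider the matrix whose rows are the coefficients of their images under $\Theta$. By \eqref{eq:Taylor}, applied to a basis of $P_m$ compatible with $\tv$, every maximal minor of this matrix has value at least $W_m(\tv)$. We now exhibit a minor of small value.

By \eqref{eq:leading}, the lowest order term of the image of \eqref{eq:basis} is
\[
\pm(\pi\gamma)^F\,(U_2\beta)^J\,(Q^Ia^B)(U_1\alpha).
\]
Group these terms into blocks according to $F$, $j=|J|$ and $i=2|I|+|B|$. Different blocks involve disjoint sets of monomials. Put $m'=m-2|F|-j$. If $i\le2m'-h$, then all products $Q^Ia^B$ of degree $i$ occur in the block. Up to an invertible matrix over $\cO$, its matrix of coefficients is $\pi^{|F|}\,\mathrm{Sym}^jU_2\otimes\mathrm{Sym}^iU_1$. The value of its determinant is the size of the block times
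\[
|F|u+\frac{j\,\iota_2}{N-2h}+\frac{i\,\iota_1}h .
\]
If $2m'-h<i\le2m'$, the block consists of some of the rows of such a matrix. By Laplace expansion, it has a maximal minor whose value is at most that of the full determinant. These blocks contribute $O(m^N)$ in total. There are no blocks with $i>2m'$.

Take the columns selected in all the blocks. The resulting square matrix is block triangular with respect to the order, so its determinant is the product of the chosen minors. In \eqref{eq:basis}, the average exponent of each $\ell_i$ and each $z_j$ is $\frac m{N+1}+o(m)$, and that of each $G_j$ is $\frac m{2(N+1)}+o(m)$. Dividing by $m\dim P_m$ and letting $m\to\infty$, we obtain
\[
\hS(\tv)\le\frac{hu}2+\iota_2+2\iota_1\le A(\tv)-\frac{hu}2+\big(A(v)-u\big),
\]
where the second inequality is \eqref{eq:iotas}. The proposition follows from \eqref{eq:A and S}.
\end{proof}

\section{Complete intersections of small index}\label{sec:proof}

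We now combine the two cases. The numbers $b,e,\sigma,h$ are those of the introduction.

\begin{thm}\label{thm:criterion}
Let $X$ be a smooth Fano complete intersection of index $r$ and multidegree $2\le d_1\le\dots\le d_c$ that is not a quadric hypersurface. Assume that either
\begin{enumerate}
\item $b=0$ and $r\sigma\le e$, or
\item $r\le e$ and $r(\sigma-\frac h2)<e$.
\end{enumerate}
Then $X$ is uniformly K-stable.
\end{thm}

\begin{proof}
Suppose that $\delta(X;L)\le r$, so that Sections \ref{sec:lift} and \ref{sec:cases} apply with $\varepsilon=0$.

In case (1) we have $d_1\ge3$, so $q>c$ by Proposition \ref{prop:minimal rank}. Then $u\le A(v)$ by Proposition \ref{prop:larger rank}, and Lemma \ref{lem:ambient} gives
\[
(n+1)S(v)<(1+\sigma)A(v)\le\frac{n+1}r\,A(v).
\]
This contradicts $A(v)\le rS(v)$.

In case (2), set
\[
\gamma=\max_{0\le s\le1}\ \min\Big\{\sigma s,\ \Big(\sigma-\frac h2\Big)s+1-s\Big\}.
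\]
The first entry vanishes at $s=0$. For $s>0$ the second is less than $\frac er$, because $\sigma-\frac h2<\frac er$ and $1\le\frac er$. Hence $\gamma<\frac er$, that is, $\frac{n+1}{1+\gamma}>r$. Consider any $\Gamma$ and $\varepsilon$ as in Section \ref{sec:lift}, and suppose that $q>c$. Lemma \ref{lem:ambient} and Proposition \ref{prop:larger rank}, with $s=u/A(v)$, give $\hS(v)\le(1+\gamma)A(v)$. As $v(\Gamma)\le T(v)\le\hS(v)$, it follows that
\[
\delta=\frac{A(v)-\varepsilon v(\Gamma)}{S(v)}\ge(n+1)\Big(\frac1{1+\gamma}-\varepsilon\Big).
\]
The right side exceeds $r$ when $\varepsilon$ is less than some $\varepsilon_0>0$ that depends only on $n$ and the multidegree. So for $0\le\varepsilon<\varepsilon_0$ we must have $q=c$, and Proposition \ref{prop:minimal rank} applies.

We use it twice. With $\varepsilon=0$, it gives a valuation $v_0$ such that $A(v_0)=rS(v_0)$ and $T(v_0)>2S(v_0)$. Choose an effective $\Gamma\sim_\bQ L$ with $v_0(\Gamma)>2S(v_0)$, and let $\varepsilon>0$ be a sufficiently small rational number. Then $(X,\varepsilon\Gamma)$ is klt and
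\[
\delta(X,\varepsilon\Gamma;L)\le\frac{A(v_0)-\varepsilon v_0(\Gamma)}{S(v_0)}<r-2\varepsilon .
\]
So this pair satisfies the assumptions of Section \ref{sec:lift} with $t>\varepsilon$. This contradicts Proposition \ref{prop:minimal rank}.
\end{proof}

\begin{thm}\label{thm:index three}
Let $X$ be a smooth Fano complete intersection of index $r\le3$ that is neither a linear space nor a quadric. Then $X$ is uniformly K-stable.
\end{thm}

\begin{proof}
We may assume that all $d_j\ge2$. Since $1-\frac1d\le\frac{d-1}3$ for $d\ge3$, we have
\[
\sigma\le\frac b2+\frac{e-b}3 .
\]
If $b=0$, Theorem \ref{thm:criterion}(1) applies. Let $b\ge1$. If $e<r$, then $X$ is an intersection of two quadrics, which is K-stable by \cite{AGP06} (see also \cite{CDG26}) and hence uniformly K-stable by \cite{LXZ22}. So we may assume that $r\le e$, and it suffices to check that $r(\sigma-\frac h2)<e$.

For $r=1$ this is clear. For $r=2$ it is clear unless all the equations are quadrics. In that case $\sigma=\frac e2$ and $n=c+1\ge3$, so $h\ge1$ and the inequality holds. For $r=3$ we have $n=e+2\ge b+2(c-b)+2$. Hence $h\ge\frac b2$, and
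\[
\sigma-\frac h2\le\frac b4+\frac{e-b}3<\frac e3 .\qedhere
\]
\end{proof}

\begin{cor}\label{cor:further}
Let $X$ be a smooth Fano complete intersection of $c\ge2$ hypersurfaces of degree at least two. Assume that $n\le5$, or that $r=4$, $n\ge7$ and no $d_j$ equals three. Then $X$ is K-stable.
\end{cor}

\begin{proof}
If $n\le5$, then either $r\le3$ and Theorem \ref{thm:index three} applies, or $X$ is an intersection of two quadrics and \cite{AGP06} applies. In the second case of the statement we have $e\ge4$ and $\sigma\le\frac b2+\frac{e-b}4$. If $b=0$, we use Theorem \ref{thm:criterion}(1). If $b\ge1$, then $n\ge b+2(c-b)+3$ gives $h>\frac b2$, and we use Theorem \ref{thm:criterion}(2).
\end{proof}

\begin{rem}
Cubic equations are the main obstacle in index four. Each contributes $\frac23$ to $\sigma$ but only $\frac12$ to $\frac e4$. They cannot be included in Lemma \ref{lem:height}, because the quadratic part of a cubic equation may vanish on the whole tangent space, as it does at an Eckardt point.
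\end{rem}

\end{document}
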